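\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{ques}[teo]{Question}
\newtheorem{teoi}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[teo]{Remark}
\newtheorem{exa}[teo]{Example}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\Gm}{\Gamma}
\newcommand{\spt}{\mathrm{supp}\,}
\newcommand{\un}{\mathbf{1}}

\begin{document}

\begin{center}
\Large Recurrent lamplighters, Poisson boundaries\\ and multiple ergodicity
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{.5cm}

\centerline{\textsc{Abstract}}

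\begin{center}
\parbox{10.5cm}{\small
The known descriptions of the Poisson boundary of a wreath product rely on the stabilisation of the lamps.
Over a recurrent base no lamp stabilises, yet the boundary is often non-trivial.
It is proved here that, for every non-degenerate measure with finite first moment, the boundary then consists of one point of a Poisson boundary of the lamp group at each site.
Together with a theorem of Frisch and Silva, this identifies the boundary of all such measures on all wreath products of finitely generated groups.
The result extends to permutational wreath products, and it fails if only finite entropy is assumed.
As an application, a single solvable group has, for every $k \geq 2$, a simple random walk whose Poisson boundary has an ergodic $k$-th power and a non-ergodic $(k+1)$-th power.
}
\end{center}

\section{Introduction}\label{s-intro}

The Poisson boundary of a random walk on a group is the probability space which records the asymptotic behaviour of its trajectories.
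Wreath products $A \wr Q$ have been a test case for its identification since the work of Kaimanovich \& Vershik \cite{KV}.
They observed that, for a finitely supported walk whose projection to the base $Q$ is transient, each lamp changes only finitely many times, and they asked whether the final configuration is the whole boundary.
After work of Erschler \cite{Ers11} and Lyons \& Peres \cite{LP}, among others, Frisch \& Silva \cite{FS} gave a positive answer for all finitely generated groups $A$ and $Q$ and all non-degenerate measures with finite first moment and transient projection.
(A measure is {\bfseries non-degenerate} if the semigroup generated by its support is the whole group.)
These results depend on the stabilisation of the lamps, and Frisch \& Silva point out that no candidate for the boundary is known in its absence.

Under a first moment condition, the remaining case is that of a recurrent base, for instance a centred walk on $\zz$.
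If $A$ is Abelian, or more generally FC-hypercentral, the boundary is then trivial (\cite[Proposition 6.3]{KV}, \cite[Proposition 4.9]{LP}).
For other lamp groups it need not be: $F_2 \wr \zz$ is not amenable, and the solvable group $(\zz/2\zz \wr \zz^3) \wr \zz$ also has non-constant bounded harmonic functions.

The main result of this paper identifies the boundary in the recurrent case, for arbitrary finitely generated lamp groups.
It is stated for the permutational wreath product $A \wr_X Q$, where $Q$ acts transitively on a set $X$; the usual wreath product corresponds to $X = Q$.
When the walk induced on $X$ is recurrent, the lamplighter returns infinitely often to each site $x$.
The values of the lamp at $x$ during these visits form a random walk on $A$, whose step distribution $\mu_A$ does not depend on $x$.
This walk determines a point $\xi(x)$ of the Poisson boundary $B_A$ of $(A,\mu_A)$.

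\begin{teoi}\label{teomain}
Let $A$ and $Q$ be finitely generated groups, let $Q$ act transitively on $X$, and let $\mu$ be a non-degenerate probability measure with finite first moment on $A \wr_X Q$.
Assume that the walk induced on $X$ is recurrent, and let $\zeta$ be the point of the Poisson boundary $B_Q$ determined by the projected walk on $Q$.
Then the Poisson boundary of $\mu$ is $B_Q \times B_A^X$, endowed with the law of $\big(\zeta, (\xi(x))_{x \in X}\big)$.
\end{teoi}
This is a special case of Theorem \ref{teorec}, which only needs finite entropy and a first moment for the lamps.
The measure is not assumed to be symmetric, and one step may change many lamps in a correlated way.
The proof uses Kaimanovich's conditional entropy criterion, and conditions on a coarse version of the base trajectory, as in \cite{LP} and \cite{FS}.
The further ingredient is to follow each lamp on its own clock, given by the visits to its site.
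Recurrence then shows that the total amount by which these clocks undershoot or overshoot the real time is sublinear.

For Abelian lamps $B_A$ is a point, and Theorem \ref{teomain} says that bounded harmonic functions come from $Q$.
This case is due to Gournay \cite[\S5]{Gou}, who needs no moment condition.
For general lamps such a condition is needed: Proposition \ref{propsharp} gives a symmetric measure of finite entropy for which $B_A$ and $B_Q$ are trivial while the Poisson boundary is not.
Measures with heavy tails and non-stabilising lamps are therefore not covered by the present description.
For measures with a first moment, the picture is now complete.

\begin{teoi}\label{teoall}
Let $A \neq \{e\}$ and $Q$ be finitely generated groups, and let $\mu$ be a non-degenerate probability measure with finite first moment on $A \wr Q$.
The Poisson boundary of $\mu$, with its hitting measure, is
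\begin{itemize}
\item[(a)] the space $A^Q$ of final configurations, if the projection of $\mu$ to $Q$ is transient (Frisch \& Silva);
\item[(b)] the space $B_A^Q$, if this projection is recurrent.
\end{itemize}
\end{teoi}
This is Corollary \ref{corall}.
As $\mu_A$ has a finite first moment, the theorem can be applied again to $A$, which describes the boundary of iterated wreath products (Example \ref{exaiter}).

The boundaries in (b) have unusual ergodic properties.
Following Kakutani \& Parry \cite{KP}, call {\bfseries ergodic index} of a non-singular action on $(B,\nu)$ the supremum of the integers $n$ such that the diagonal action on $(B^n, \nu^{\otimes n})$ is ergodic.
By Kaimanovich's double ergodicity theorem \cite{Kai03}, the Poisson boundary of a non-degenerate symmetric measure has ergodic index at least $2$.
The index is exactly $2$ as soon as the group has non-zero second bounded cohomology (see Burger \& Monod \cite{BM}), for instance for non-elementary hyperbolic groups.
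Monod \cite[Problem H]{Mon06} asked how far beyond two factors the ergodicity of an amenable action can go, and later showed that $A \wr \zz$ always has an amenable action of infinite ergodic index \cite{Mon22}.
The values which can occur for Poisson boundaries do not seem to have been determined.
It turns out that Kaimanovich's inequality is the only restriction, even for simple random walks on a fixed group.

\begin{teoi}\label{teoindex}
Let $K$ be any finitely generated group and $\Gm := \big((\zz/2\zz \wr \zz^5) \times K\big) \wr \zz$.
For every $k \in \{2,3,4,\ldots\} \cup \{\infty\}$, there is a finite symmetric generating set of $\Gm$ such that the Poisson boundary of the simple random walk is non-trivial and has ergodic index exactly $k$.
\end{teoi}
This is proved in Section \ref{s-gen}.
The group $\Gm$ is solvable of derived length $3$ if $K$ is trivial, and it is non-amenable if $K$ is.
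The generating sets are chosen so that the points $\xi(x)$ are independent, with one law on the left of the origin and another on the right.
Up to the action of the lamp group, $k$ samples cannot distinguish these two laws, whereas $k+1$ samples can.
So $k+1$ boundary points are able to locate the origin, and $k$ points are not.

\section{Boundaries and conditional entropy}\label{s-bnd}

Let $\mu$ be a non-degenerate probability measure on a countable group $G$.
The associated random walk is $w_n := w_0 g_1 \cdots g_n$, where the $g_i$ are independent with law $\mu$; unless stated otherwise, $w_0 = e$.
A function $f$ is $\mu$-harmonic if $f(x) = \sum_g f(xg)\mu(g)$ for all $x$.
Convolution powers are written $\mu^n$, and $\check\mu(g) := \mu(g^{-1})$.

A {\bfseries $\mu$-boundary} is a standard Borel $G$-space $B$ together with a measurable map $\xi$ from trajectories to $B$, defined almost surely for every starting point, which commutes with left multiplication and does not change when the first term of the trajectory is deleted.
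The space $B$ is endowed with the law $\nu$ of $\xi$ for $w_0 = e$.
This measure is quasi-invariant and satisfies $\mu * \nu = \nu$.
The {\bfseries Poisson boundary} is the $\mu$-boundary of which all the others are quotients.
A point of it is the same as the collection of the limits of the bounded harmonic functions along a trajectory.
When it is trivial, $G$ is called {\bfseries $\mu$-Liouville}.

Shannon entropy and conditional entropy are denoted by $H(\cdot)$ and $H(\cdot \mid \cdot)$.
The following criterion is due to Kaimanovich \cite[Theorems 4.5 and 4.6]{Kai00}; see also \cite[Theorem 3.2]{KV}.

\begin{teo}\label{teocrit}
Assume that $H(\mu) < \infty$ and let $\xi$ be a $\mu$-boundary.
Then $\frac1n H(w_n \mid \xi)$ converges, and its limit is $0$ if and only if $\xi$ is the Poisson boundary.
In particular, $G$ is $\mu$-Liouville if and only if $H(w_n) = o(n)$.
\end{teo}

Conditional entropies will be bounded with Gibbs' inequality: if $Z$ takes countably many values and $q$ is an $\mathcal{F}$-measurable random measure of mass at most $1$ on the set of these values, then
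\begin{equation}\label{gibbs}
H(Z \mid \mathcal{F}) \leq \ee\big[-\log q(Z)\big].
\end{equation}

The next lemma is only needed in Section \ref{s-gen}.
It is a variant of \cite[Lemma 6.1]{Gou}, and an instance of the classical zero--two law.

\begin{lem}\label{lemsquare}
Let $\kappa$ be a probability measure on $G$ with $\kappa^3(e) > 0$.
Then every bounded $\kappa^2$-harmonic function is $\kappa$-harmonic.
\end{lem}
\begin{proof}
Let $P$ be the Markov operator of $\kappa$, assume that $P^2 f = f$, and put $g := f - Pf$.
Then $Pg = -g$, so $P^3 g = -g$.
With $a := \kappa^3(e)$, the operator $P^3 - aI$ has norm $1-a$ on $\ell^\infty(G)$.
Hence $(1+a)\|g\|_\infty \leq (1-a)\|g\|_\infty$, and $g = 0$.
\end{proof}

\section{Lamps over a recurrent action}\label{s-rec}

Let $A$ be a finitely generated group with word length $|\cdot|$, and let $Q$ be a countable group acting transitively on a set $X$ with base point $o$.
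The elements of $\Gm := A \wr_X Q$ are the pairs $(\phi,s)$, where $\phi : X \to A$ is finitely supported and $s \in Q$.
The product is
\[
(\phi,s)(\phi',s') = \big(x \mapsto \phi(x)\,\phi'(s^{-1}x),\; ss'\big).
\]
Let $\mu$ be a non-degenerate probability measure on $\Gm$, with projection $\mu_Q$ to $Q$.
Write $g_n = (\phi_n, s_n)$ for the steps, $w_n = (\Phi_n, S_n)$ for the positions and $(\mathcal{F}_n)$ for the natural filtration.
With $Y^x_n := S_n^{-1}x$, one has
\begin{equation}\label{eqstep}
\Phi_n(x) = \Phi_{n-1}(x)\, \phi_n(Y^x_{n-1}), \qquad Y^x_n = s_n^{-1} Y^x_{n-1}.
\end{equation}
Thus $(Y^x_n)_n$ is an irreducible Markov chain started at $x$, the {\bfseries walk induced on $X$}.
It is assumed to be recurrent throughout this section.
The counting measure is invariant for this chain.
The reversed chain, whose steps are $y \mapsto sy$ with $s$ of law $\mu_Q$, has the transposed kernel, so it is irreducible and recurrent as well.

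Let $\tau^x_0 < \tau^x_1 < \cdots$ be the times $n \geq 0$ at which $Y^x_n = o$, that is, $S_n o = x$.
The {\bfseries induced lamp measure} $\mu_A$ is the law of $\Phi_{\tau^o_1}(o)$.
By \eqref{eqstep} and the strong Markov property, $\big(\Phi_{\tau^x_j}(x)\big)_{j \geq 0}$ is a $\mu_A$-random walk on $A$ with a random starting point.
The measure $\mu_A$ is non-degenerate: the element of $\Gm$ which multiplies the lamp at $o$ by $a$ is a product of elements of $\spt \mu$, and cutting the corresponding path at its visits to $o$ writes $a$ as a product of elements of $\spt \mu_A$.

Let $B_A$ and $B_Q$ be the Poisson boundaries of $\mu_A$ and $\mu_Q$.
Let $\xi(x) \in B_A$ be the boundary point of $\big(\Phi_{\tau^x_j}(x)\big)_j$, and let $\zeta \in B_Q$ be that of $(S_n)_n$.
Deleting the first term of $(w_n)$ deletes at most the first term of each of these sequences.
Multiplying $(w_n)$ on the left by $(\psi,s)$ replaces $\zeta$ by $s\zeta$ and $\xi(x)$ by $\psi(x)\,\xi(s^{-1}x)$.
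So $\Xi := \big(\zeta, (\xi(x))_{x \in X}\big)$ is a $\mu$-boundary.

The moment condition which will be used is
\begin{equation}\label{eqmom}
M := \ee \sum_{y \in X} |\phi_1(y)| < \infty .
\end{equation}
Put $t^x_j := |\phi_j(Y^x_{j-1})|$.
This is the length of the change made to the lamp at $x$ by the $j$-th step, and $\ee \sum_x t^x_j = M$.

\begin{lem}\label{lemkac}
One has $\ee \sum_{j=1}^{\tau^o_1} t^o_j = M$.
In particular, under \eqref{eqmom}, $\mu_A$ has a finite first moment, and hence finite entropy.
\end{lem}
\begin{proof}
For an irreducible recurrent chain, the expected number of visits to $y$ during an excursion from $o$ is the unique invariant measure with mass $1$ at $o$.
Here it is the counting measure.
As $\phi_j$ is independent of $\mathcal{F}_{j-1}$,
\[
\ee \sum_{j=1}^{\tau^o_1} t^o_j = \sum_{y \in X} \ee\, \#\{0 \leq j < \tau^o_1 \mid Y^o_j = y\} \cdot \ee|\phi_1(y)| = M. \qedhere
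\]
\end{proof}

The next lemma says that few sites are visited, and that little happens to a lamp before the first visit to its site.

\begin{lem}\label{lemsmall}
\begin{itemize}
\item[(a)] For every $y \in X$, the number $r_n(y) := \#\{S_j y \mid 0 \leq j < n\}$ satisfies $\ee\, r_n(y) = o(n)$.
\item[(b)] Under \eqref{eqmom}, $b_n := \ee \sum_{x \in X} \sum_{j=1}^{n \wedge \tau^x_0} t^x_j = o(n)$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Count each point at the last time $j<n$ at which it equals $S_j y$.
The condition $S_i y \neq S_j y$ reads $s_i^{-1} \cdots s_{j+1}^{-1} y \neq y$.
So $\ee\, r_n(y)$ is the sum over $j < n$ of the probability that the induced walk started at $y$ does not return to $y$ within $n-1-j$ steps.
These probabilities tend to $0$ as $n-1-j \to \infty$.

(b) Fix $j$ and substitute $x = S_{j-1}y$, so that $t^x_j = |\phi_j(y)|$.
The condition $j \leq \tau^x_0$ means that $s_{i+1} \cdots s_{j-1} y \neq o$ for all $0 \leq i \leq j-1$.
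This event is independent of $\phi_j$.
Its probability $\varepsilon_j(y)$ is the probability that the reversed chain started at $y$ avoids $o$ up to time $j-1$, which tends to $0$ as $j \to \infty$.
Hence $b_n = \sum_{j=1}^n \sum_y \varepsilon_j(y)\, \ee|\phi_1(y)|$, and the inner sum tends to $0$ by dominated convergence.
\end{proof}

Now fix integers $m, n \geq 1$.
For each $x$, cut the time after $\tau^x_0$ into the {\bfseries blocks} $]\tau^x_{(i-1)m}, \tau^x_{im}]$, $i \geq 1$.
The increment of the lamp at $x$ over its $i$-th block is
\[
Z^x_i := \Phi_{\tau^x_{(i-1)m}}(x)^{-1}\, \Phi_{\tau^x_{im}}(x).
\]
Let $k_x$ be the number of $i \geq 1$ with $\tau^x_{(i-1)m} < n$.
The last of these blocks may end after time $n$.
The reason for including it is that
\begin{equation}\label{eqpast}
\{k_x \geq i\} \in \mathcal{F}_{\tau^x_{(i-1)m}},
\end{equation}
so that this event is independent of the steps made from the $i$-th block on.
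Let $n_x := \tau^x_{m k_x}$ if $k_x \geq 1$, and $n_x := n$ otherwise; in both cases $n_x \geq n$.
Finally, put $a_x := \Phi_{n \wedge \tau^x_0}(x)$ and $c_x := \Phi_n(x)^{-1}\Phi_{n_x}(x)$.
Then
\begin{equation}\label{eqdecomp}
\Phi_n(x) = a_x\, Z^x_1 \cdots Z^x_{k_x}\, c_x^{-1}.
\end{equation}

\begin{lem}\label{lemblocks}
Assume \eqref{eqmom}.
For fixed $m$, as $n \to \infty$,
\[
\ee \sum_x k_x \leq \frac{n}{m} + o(n) \qquad \textrm{and} \qquad \ee \sum_x \big(|a_x| + |c_x|\big) = o(n).
\]
\end{lem}
\begin{proof}
If $\ell_x$ is the number of times $0 \leq j<n$ with $S_j o = x$, then $k_x = \lceil \ell_x/m \rceil$ and $\sum_x \ell_x = n$.
So $\sum_x k_x \leq n/m + r_n(o)$, and the first estimate follows from Lemma \ref{lemsmall}(a).
It is also clear that $\ee \sum_x |a_x| \leq b_n$.

To bound the $c_x$, split the sum of the $t^x_j$ over $1 \leq j \leq n_x$ in two ways:
\[
\sum_{j \leq n} t^x_j + \sum_{n < j \leq n_x} t^x_j \;=\; \sum_{j \leq n \wedge \tau^x_0} t^x_j + \sum_{i \geq 1} \un_{\{k_x \geq i\}} \sum_{\tau^x_{(i-1)m} < j \leq \tau^x_{im}} t^x_j .
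\]
Sum over $x$ and take expectations.
The first term on the left gives $nM$, and the second one is at least $\ee\sum_x |c_x|$.
By \eqref{eqpast} and Lemma \ref{lemkac}, the right-hand side gives $b_n + mM\, \ee \sum_x k_x$.
Therefore
\[
\ee \sum_x |c_x| \leq b_n + mM\Big(\frac{n}{m} + \ee\, r_n(o)\Big) - nM = b_n + mM\, \ee\, r_n(o),
\]
which is $o(n)$ by Lemma \ref{lemsmall}.
\end{proof}

\begin{teo}\label{teorec}
Let $\mu$ be a non-degenerate probability measure on $A \wr_X Q$ which has finite entropy and satisfies \eqref{eqmom}.
If the walk induced on $X$ is recurrent, then $\Xi$ is the Poisson boundary of $\mu$.
\end{teo}
\begin{proof}
By Theorem \ref{teocrit}, it suffices to show that $\lim_n \frac1n H(w_n \mid \Xi) = 0$.
Fix integers $m, T \geq 1$ and a finite set $F \subset X$, and let $n$ tend to infinity along the multiples of $T$.
The position $w_n$ will be recovered from three sets of data, which describe respectively the sites involved, the correcting terms in \eqref{eqdecomp}, and the blocks.

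\emph{The sites.}
For $i \geq 1$, let
\[
J_i := S_{(i-1)T}^{-1} \bigcup_{(i-1)T < j \leq iT} S_{j-1}\big(\spt \phi_j \cup \{o\}\big) \qquad \textrm{and} \qquad J'_i := J_i \setminus F.
\]
The finite set $J_i$ is a function of the steps $g_j$ with $(i-1)T < j \leq iT$, and its law does not depend on $i$.
One has $H(J_1) \leq T H(\mu) < \infty$ and $\ee|J_1| \leq T(M+1)$.
When $F$ increases to $X$, the probability $p$ of the event $\{J'_1 \neq \emptyset\}$ tends to $0$.
So does $\ee|J'_1|$, by dominated convergence, and so does $H(J'_1)$, because
\[
H(J'_1) \leq -(1-p)\log(1-p) - \sum_{J \not\subset F} \pp(J_1 = J) \log \pp(J_1 = J).
\]

Let $\mathcal{D}_1 := (S_{iT}, J'_i)_{1 \leq i \leq n/T}$.
The pair $\big(S_{(i-1)T}^{-1}S_{iT},\, S_{(i-1)T}^{-1}\zeta\big)$ has the same law as $(S_T,\zeta)$, so the chain rule gives
\begin{equation}\label{eqD1}
H(\mathcal{D}_1 \mid \Xi) \leq \frac{n}{T}\big(H(S_T \mid \zeta) + H(J'_1)\big).
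\end{equation}
The data $\mathcal{D}_1$ determine $S_n$, as well as the finite set
\[
D := \bigcup_{1 \leq i \leq n/T} S_{(i-1)T}\,(F \cup J'_i).
\]
This set contains every site which is visited before time $n$, and every site whose lamp is changed by one of the first $n$ steps.
Hence $a_x = c_x = e$ and $k_x = 0$ for $x \notin D$.
By Lemma \ref{lemsmall}(a),
\[
\ee|D| \leq \sum_{y \in F} \ee\, r_n(y) + \frac{n}{T}\,\ee|J'_1| = \frac{n}{T}\,\ee|J'_1| + o(n).
\]

\emph{The correcting terms.}
Let $\mathcal{D}_2 := (a_x, k_x, c_x)_{x \in D}$.
As $A$ is finitely generated, there is a constant $C$ such that $\sum_{a \in A} e^{-C(|a|+1)} \leq 1$.
Apply \eqref{gibbs} with the measure $\prod_{x \in D} e^{-C(|a_x|+|c_x|+2)}\, 2^{-k_x-1}$.
By Lemma \ref{lemblocks},
\begin{align}
H(\mathcal{D}_2 \mid \mathcal{D}_1) &\leq C\, \ee\sum_x \big(|a_x|+|c_x|\big) + (2C+1)\,\ee|D| + \ee\sum_x k_x \notag \\
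&\leq (2C+1)\frac{n}{T}\,\ee|J'_1| + \frac{n}{m} + o(n). \label{eqD2}
\end{align}

\emph{The blocks.}
Let $\mathcal{D}_3 := (Z^x_i)_{x \in D,\, 1 \leq i \leq k_x}$.
Consider the $\mu_A$-random walk started at $e$.
Let $p(\cdot \mid \eta)$ be the conditional law of its position at time $m$ given its boundary point $\eta \in B_A$, and let $h_m$ be the corresponding conditional entropy.
For $i \leq k_x$, put
\[
\eta^x_i := \big(a_x Z^x_1 \cdots Z^x_{i-1}\big)^{-1} \xi(x).
\]
As $\eta^x_i$ only involves the blocks preceding the $i$-th one, the product $\prod_{x \in D} \prod_{i \leq k_x} p(Z^x_i \mid \eta^x_i)$ defines a probability measure on the possible values of $\mathcal{D}_3$, and this measure is a function of $(\Xi, \mathcal{D}_1, \mathcal{D}_2)$.

On the event $\{k_x \geq i\}$ one has $a_x Z^x_1 \cdots Z^x_{i-1} = \Phi_{\tau^x_{(i-1)m}}(x)$.
So $Z^x_i$ and $\eta^x_i$ are the position at time $m$ and the boundary point of the $\mu_A$-random walk which is built from the steps made after $\tau^x_{(i-1)m}$.
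By \eqref{eqpast}, this walk is independent of $\{k_x \geq i\}$.
Hence \eqref{gibbs} gives
\begin{align}
H(\mathcal{D}_3 \mid \Xi, \mathcal{D}_1, \mathcal{D}_2) &\leq \sum_{x \in X} \sum_{i \geq 1} \ee\Big[-\un_{\{k_x \geq i\}} \log p(Z^x_i \mid \eta^x_i)\Big] \notag \\
&= h_m\, \ee\sum_x k_x \;\leq\; \frac{h_m}{m}\, n + o(n). \label{eqD3}
\end{align}

By \eqref{eqdecomp}, $w_n$ is a function of $(\mathcal{D}_1, \mathcal{D}_2, \mathcal{D}_3)$.
Adding \eqref{eqD1}, \eqref{eqD2} and \eqref{eqD3} yields
\[
\lim_{n} \frac{H(w_n \mid \Xi)}{n} \leq \frac{H(S_T \mid \zeta) + H(J'_1) + (2C+1)\,\ee|J'_1|}{T} + \frac{1 + h_m}{m}.
\]
Letting $F$ increase to $X$ removes the two terms involving $J'_1$.
The measures $\mu_Q$ and $\mu_A$ have finite entropy (the latter by Lemma \ref{lemkac}), so $H(S_T \mid \zeta) = o(T)$ and $h_m = o(m)$ by Theorem \ref{teocrit}.
It remains to let $T$ and $m$ tend to infinity.
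\end{proof}

If $Q$ is finitely generated, the word length of $(\phi,s)$ for the standard generators is at least $\sum_y |\phi(y)|$.
A finite first moment then implies both \eqref{eqmom} and finite entropy, so Theorem \ref{teomain} follows.

\begin{cor}\label{corliou}
Under the assumptions of Theorem \ref{teorec}, $A \wr_X Q$ is $\mu$-Liouville if and only if $Q$ is $\mu_Q$-Liouville and $A$ is $\mu_A$-Liouville.
\end{cor}
\begin{proof}
The laws of $\zeta$ and $\xi(o)$ are the harmonic measures on $B_Q$ and $B_A$.
So $\Xi$ is almost surely constant if and only if both spaces are trivial.
\end{proof}

\section{Examples and applications}\label{s-exa}

\begin{cor}\label{corall}
Let $A \neq \{e\}$ and $Q$ be finitely generated, and let $\mu$ be a non-degenerate probability measure with finite first moment on $A \wr Q$.
Its Poisson boundary is $A^Q$ if $\mu_Q$ is transient, and $B_A^Q$ if $\mu_Q$ is recurrent.
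\end{cor}
\begin{proof}
The transient case is \cite[Theorem 1.6]{FS}.
In the recurrent case, $B_Q$ is trivial, since a recurrent irreducible chain has no non-constant bounded harmonic function.
So Theorem \ref{teorec}, with $X = Q$, gives the result.
\end{proof}

\begin{exa}[Hyperbolic lamps]
Let $A$ be a non-elementary hyperbolic group, and let $\mu$ be as in Corollary \ref{corall}, with $\mu_Q$ recurrent.
As $\mu_A$ has a finite first moment, $B_A$ is the Gromov boundary $\partial A$ (Kaimanovich \cite{Kai00}).
So the Poisson boundary of $\mu$ is $(\partial A)^Q$.
This applies to every non-degenerate symmetric measure with finite second moment on $F_2 \wr \zz$ or $F_2 \wr \zz^2$.
\end{exa}

\begin{exa}[Iterated wreath products]\label{exaiter}
If $A$ is itself a wreath product of finitely generated groups, then Corollary \ref{corall} applies to $\mu_A$, by Lemma \ref{lemkac}.
By induction, this identifies the boundary of every non-degenerate measure with finite first moment on $\big(\cdots(\zz/2\zz \wr \zz^{d_1}) \wr \cdots\big) \wr \zz^{d_r}$.
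For instance, for such a measure on $(\zz/2\zz \wr \zz^3) \wr \zz$ with centred projection to $\zz$, the boundary is $(\zz/2\zz)^{\zz^3 \times \zz}$.
\end{exa}

\begin{exa}[Standard generators and Houghton's group]\label{exahough}
Let $X$ be infinite, and let $\mu$ be uniform on the union of a finite symmetric generating set of $Q$ and a finite symmetric generating set of the copy of $A$ at $o$.
Assume that the induced walk is recurrent and that $Q$ is $\mu_Q$-Liouville.
Given the trajectory in $Q$ and the times at which a generator of $A$ is used, the lamps perform independent simple random walks, and each of them makes infinitely many steps.
So the $\xi(x)$ are independent and identically distributed, and the Poisson boundary is a Bernoulli shift over $X$.
The action of $Q$ on it preserves the measure, and all its powers are ergodic.
For $X = Q = \zz$, this is one of the amenable spaces used by Monod \cite{Mon22} to prove the vanishing of the bounded cohomology of $A \wr \zz$.

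Take for $Q$ Houghton's group $H_3$, acting on the union $X$ of three rays.
The Schreier graph has linear growth, so it is recurrent, and $H_3$ is Liouville for symmetric finitely supported measures by Gournay \cite[\S5]{Gou}.
The group $F_2 \wr_X H_3$ is finitely presented (Cornulier \cite{Cor}) and non-amenable, and its simple random walk has Poisson boundary $(\partial F_2)^X$.
\end{exa}

The next proposition shows that \eqref{eqmom} cannot be removed from Theorem \ref{teorec} or Corollary \ref{corliou}.
Its mechanism is that one step of small entropy can randomise many lamps in the same way.
A similar phenomenon for measures of infinite entropy on direct products was found by Kaimanovich \cite{Kai25}; see also Alpeev \cite{Alp}.

\begin{prop}\label{propsharp}
Let $A := \zz/2\zz \wr \zz^3$.
There is a symmetric non-degenerate probability measure $\mu$ of finite entropy on $A \wr \zz$, which projects to a lazy simple random walk on $\zz$, such that $A$ is $\mu_A$-Liouville and $A \wr \zz$ is not $\mu$-Liouville.
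\end{prop}
\begin{proof}
An element of $A$ consists of a configuration of \emph{inner lamps} and of a \emph{cursor} in $\zz^3$.
Let $\mu_0$ be uniform on the following ten elements: the two generators of $\zz$, the six unit moves of the cursor at the site $0$, the switch $\varsigma$ of the inner lamp under this cursor, and $e$.
For $j \geq 1$, let $\lambda_j$ be the law of $(\phi,0)$, where $\phi(x) = u$ for $|x| \leq 2^{6j}$ and $\phi(x) = e$ otherwise, and where $u$ is a uniformly random configuration of inner lamps on the cube $[-2^{3j}, 2^{3j}]^3$.
Let
\[
\mu := \Big(1 - \sum_{j \geq 1} 2^{-10j}\Big)\mu_0 + \sum_{j \geq 1} 2^{-10j} \lambda_j .
\]
This measure is symmetric and non-degenerate.
It has finite entropy, since $H(\lambda_j) = O(2^{9j})$.

Let $f$ be a bounded $\mu_A$-harmonic function.
It extends to a bounded harmonic function of the Markov chain $(\Phi_n(0), S_n)$ on $A \times \zz$, by stopping this chain when $S_n = 0$.
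Let $T_j$ be the first time at which the step is drawn from $\lambda_j$.
Then $\ee\, S_{T_j}^2 \leq \ee\, T_j = 2^{10j}$.
The mean square displacement at time $T_j$ of the cursor at the site $0$ is at most the expected number of visits of $(S_n)$ to $0$ before $T_j$, which is $O(2^{5j})$.
Fix $a \in A$ and $z \in \zz^3$, and start the chain at $(a,0)$.
By Chebyshev's inequality, with probability tending to $1$ as $j \to \infty$, the step made at time $T_j$ adds to the inner lamps at the site $0$ a uniformly random configuration on a cube containing $z$.
So the total variation distance between the laws at time $T_j$ of the chains started at $(a,0)$ and at $(\delta_z a, 0)$ tends to $0$.
By optional stopping, $f(\delta_z a) = f(a)$.
Thus $f$ comes from a bounded harmonic function on $\zz^3$, and it is constant by the Choquet--Deny theorem \cite{CD}.

The entropy of $w_n$ is bounded from below as in Erschler \cite{Ers04}.
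Call a step \emph{hidden} if it is drawn from $\mu_0$ and belongs to $\{e,\varsigma\}$.
Condition on the set of hidden times and on all the other steps.
This determines the points $y_i \in \zz^3 \times \zz$, formed by the cursor at the site $S_i$ at time $i$ and by $S_i$.
The inner lamps of $w_n$ are a known configuration plus $\sum \epsilon_i \delta_{y_{i-1}}$, where the sum is over the hidden times $i \leq n$ and the $\epsilon_i$ are independent uniform bits.
So $H(w_n)$ is at least $\log 2$ times the expected number of distinct points $y_{i-1}$ in this sum.

Consider the event that the $i$-th step is hidden, that the next one moves the cursor, and that this cursor never comes back to the place it left.
As $\zz^3$ is transient, this event has a probability $c > 0$, which does not depend on $i$.
Different indices $i$ for which it occurs give different points $y_{i-1}$.
Hence $H(w_n) \geq cn\log 2$, and Theorem \ref{teocrit} concludes the proof.
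\end{proof}

\section{Generating sets and multiple ergodicity}\label{s-gen}

In general, the points $\xi(x)$ are correlated.
They are independent for the following measures on $\Gm := A \wr \zz$, for which the lamp at $x$ should be thought of as sitting on the edge $\{x,x+1\}$.
For $a \in A$, let $t_a := (\delta^a_0, 1)$, where $\delta^a_x$ takes the value $a$ at $x$ and $e$ elsewhere.
Its inverse is $(\delta^{a^{-1}}_{-1}, -1)$.
Given a finitely supported probability measure $\theta$ on $A$, put
\[
\mu_\theta := \tfrac12 \sum_{a \in A} \theta(a)\big(\delta_{t_a} + \delta_{t_a^{-1}}\big) \qquad \textrm{and} \qquad \sigma := \theta * \check\theta .
\]
So the lamp of an edge is multiplied by an element of law $\theta$ when the edge is crossed to the right, and by an element of law $\check\theta$ when it is crossed to the left.

It will be assumed that $\spt\sigma$ generates $A$.
Since $t_a t_b^{-1} = (\delta_0^{ab^{-1}}, 0)$, the symmetric measure $\mu_\theta$ is then non-degenerate.
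Let $(B_A, \nu^+)$ be the Poisson boundary of $\sigma$, and let $\nu^- := \check\theta * \nu^+$.
The measures $\nu^+$ and $\nu^-$ are equivalent, as $\nu^+$ is quasi-invariant.

\begin{lem}\label{lemprod}
The Poisson boundary of $\mu_\theta$ is $B := B_A^\zz$, with the measure
\[
\nu := \bigotimes_{x<0} \nu^- \otimes \bigotimes_{x \geq 0} \nu^+ .
\]
\end{lem}
\begin{proof}
The induced lamp measure is $\frac12(\delta_e + \sigma)$.
It has the same harmonic functions as $\sigma$, and removing its lazy steps from a trajectory does not change the boundary point.
By Corollary \ref{corall}, it remains to compute the law of $(\xi(x))_x$.

The crossings of a given edge alternate in direction.
The first one is to the right if $x \geq 0$, and to the left if $x<0$.
So, given the base trajectory, the lamps receive independent sequences of independent factors, with laws $\theta, \check\theta, \theta, \ldots$ for $x \geq 0$ and $\check\theta, \theta, \check\theta, \ldots$ for $x<0$.
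These laws do not depend on the base trajectory, and $\xi(x)$ is a function of the sequence received at $x$.
Its law is $\nu^+$ in the first case and $\check\theta * \nu^+$ in the second.
\end{proof}

\begin{prop}\label{properg}
Let $n \geq 1$.
The action of $\Gm$ on $(B^n, \nu^{\otimes n})$ is ergodic if and only if $(\nu^+)^{\otimes n}(E) = (\nu^-)^{\otimes n}(E)$ for every Borel set $E \subset B_A^n$ which is invariant under the diagonal action of $A$.
\end{prop}
\begin{proof}
Identify $B^n$ with $(B_A^n)^\zz$, and let $\mathcal{I}$ be the $\sigma$-algebra of $A$-invariant Borel subsets of $B_A^n$.

Assume that the two measures agree on $\mathcal{I}$, and let $\Omega \subset B^n$ be a $\Gm$-invariant Borel set.
For a finite set $J \subset \zz$, let $f_J$ be obtained from $\un_\Omega$ by integrating out the coordinates outside $J$.
This function is $A^J$-invariant, so it is $\mathcal{I}$-measurable in each variable when the others are fixed.
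It is therefore fixed by the conditional expectation onto $\mathcal{I}$ in each variable, hence by the product of these operators.
So $f_J$ agrees almost everywhere with an $\mathcal{I}^{\otimes J}$-measurable function.
By martingale convergence, $\Omega$ agrees up to a null set with an element of $\mathcal{I}^{\otimes \zz}$, which is shift-invariant up to a null set.
On $\mathcal{I}^{\otimes\zz}$, the measure $\nu^{\otimes n}$ is a product of identical factors.
Bernoulli shifts being ergodic, $\Omega$ has measure $0$ or $1$.

Conversely, let $E \in \mathcal{I}$ be such that the numbers $p^\pm := (\nu^\pm)^{\otimes n}(E)$ differ.
Replacing $E$ by its complement if necessary, and using that $\nu^+$ and $\nu^-$ are equivalent, one may assume that $0 < p^- < p^+ < 1$.
Let $b_x \in \{0,1\}$ indicate whether the coordinate at $x$ belongs to $E$.
These variables are independent, with mean $p^-$ for $x<0$ and $p^+$ for $x \geq 0$.
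The lamps fix the sequence $b$, and $\zz$ shifts it.

Define $v : \zz \to \mathbb{R}$ by $v(0) = 0$ and $v(x+1) - v(x) = b_x - \frac12(p^- + p^+)$.
By the law of large numbers, $v$ tends to $+\infty$ at both ends.
Let $x_0$ be the smallest point at which it attains its minimum.
Then $(b_{x_0+j})_{j \in \zz}$ is a $\Gm$-invariant function on $B^n$.
If it were almost surely constant, $b$ would take only countably many values, whereas its law has no atoms.
So the action is not ergodic.
\end{proof}

From now on, $A := (\zz/2\zz \wr \zz^5) \times K$ and $k \geq 2$ is an integer.
As before, the lamps of $\zz/2\zz \wr \zz^5$ are called inner lamps; their configurations are written additively.
What is needed is a pair of sets which cannot be told apart, up to translation, from $k$ of their points.
Such pairs are classical in combinatorial reconstruction (Alon, Caro, Krasikov \& Roditty \cite{ACKR}, Pebody \cite{Peb}), and the one below is a simple instance.

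Let $W := \{(2^i,0,0,0,0) \mid 0 \leq i \leq 2k\}$.
Note that $|W \cap (W+p)| \leq 1$ for every $p \neq 0$.
Enumerate its points as $y_1, \ldots, y_k, z_0, \ldots, z_k$.
Let $\ff_2^W < A$ be the group of configurations supported in $W$, and let $C$ be the subgroup of those supported in $\{y_1, \ldots, y_k\}$.
For $c \in C$, put $\chi_i(c) := c(y_i)$ for $1 \leq i \leq k$, and $\chi_0 := \chi_1 + \cdots + \chi_k$.
Define
\begin{align*}
U_i &:= \{c + \delta_{z_i} \mid c \in C,\ \chi_i(c) = 0\} \quad (0 \leq i \leq k), \\
V_0 &:= \{c + \delta_{z_0} \mid c \in C,\ \chi_0(c) = 1\}, \qquad V_i := U_i \quad (1 \leq i \leq k).
\end{align*}
Each of these sets has $2^{k-1}$ elements.
Let $\alpha$ and $\beta$ be the uniform measures on $U := \bigcup_i U_i$ and $V := \bigcup_i V_i$.
Finally, let $\mathcal{O} \subset (\ff_2^W)^{k+1}$ be the union of the diagonal translates of $U_0 \times \cdots \times U_k$.
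The entries of a tuple in $\mathcal{O}$ are pairwise distinct.

\begin{lem}\label{lemdeck}
\begin{itemize}
\item[(a)] For $n \leq k$, the measures $\alpha^{\otimes n}$ and $\beta^{\otimes n}$ have the same image in the quotient of $(\ff_2^W)^n$ by the diagonal translations.
In particular, $\alpha*\alpha = \beta*\beta$.
\item[(b)] $\alpha^{\otimes (k+1)}(\mathcal{O}) \geq (k+1)^{-(k+1)}$ and $\beta^{\otimes(k+1)}(\mathcal{O}) = 0$.
\end{itemize}
\end{lem}
\begin{proof}
(a) It suffices to show that $U_{i_1} \times \cdots \times U_{i_n}$ is a diagonal translate of $V_{i_1} \times \cdots \times V_{i_n}$, for all indices $i_1, \ldots, i_n$.
As $n \leq k$, some $j \in \{0,\ldots,k\}$ does not occur among them.
If $j=0$, the two products are equal.
Otherwise, adding $\delta_{y_j}$ maps $U_i$ onto $V_i$ for every $i \neq j$.
The last assertion is the case $n=2$.

(b) The first estimate is clear.
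Assume that $l + u_i \in V_{\pi(i)}$ with $u_i \in U_i$, for all $0 \leq i \leq k$.
Then the restriction of $l$ to $\{z_0,\ldots,z_k\}$ is equal to $\delta_{z_i} + \delta_{z_{\pi(i)}}$ for every $i$.
If it were non-zero, its support would have two elements and would contain every $z_i$, which is impossible as $k \geq 2$.
So $\pi(i) = i$ for all $i$, and $l \in C$.
But then $\chi_i(l) = 0$ for $i \geq 1$ and $\chi_0(l) = 1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoindex}]
Assume first that $k$ is finite.
Let $N \geq 2$, let $I := \{\pm 1, \ldots, \pm N\}$, and let $R_K$ be a finite symmetric generating set of $K$ containing $e$.
Let $\rho$ be uniform on $R := I^5 \times R_K \subset \zz^5 \times K < A$, and put
\[
\theta := \alpha * \rho * \beta, \qquad \gamma := \alpha*\alpha = \beta*\beta .
\]
The measures $\alpha$, $\beta$ and $\rho$ are symmetric, so $\check\theta = \beta*\rho*\alpha$ and $\sigma = \alpha*\rho*\gamma*\rho*\alpha$.

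\emph{The measure $\mu_\theta$ is a simple random walk on $\Gm$.}
For $p \in I^5$, the sets $W$ and $W+p$ are disjoint.
So a product $urv$ with $u \in U$, $r \in R$ and $v \in V$ determines its three factors.
Hence $\theta$ and $\mu_\theta$ are uniform on their supports.

As $\gamma(e)>0$, the support of $\sigma$ contains all the elements $urr'u'$ with $u,u' \in U$ and $r,r' \in R$.
The products $rr'$ generate $\zz^5 \times K$, so the group generated by $\spt\sigma$ contains $u(\zz^5 \times K)u^{-1}$ for $u \in U$.
It also contains $\delta_{y_2}$, which is the sum of two elements of $U_1$.
It therefore contains all the inner lamps, and it is equal to $A$.

\emph{The power $B^k$ is ergodic.}
Put $\kappa := \rho*\gamma$ and $\nu_1 := \rho*\alpha*\nu^+$.
Then
\[
\nu^- = \beta*\nu_1, \qquad \nu^+ = \sigma*\nu^+ = \alpha*\kappa*\nu_1, \qquad \nu_1 = \rho*\alpha*\nu^+ = \kappa^2*\nu_1 .
\]
For every Borel set $E \subset B_A$, the function $a \mapsto (a\nu_1)(E)$ is thus $\kappa^2$-harmonic.
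Since $1+1-2 = 0$, one has $\kappa^3(e)>0$, and Lemma \ref{lemsquare} gives $\kappa*\nu_1 = \nu_1$.
Hence
\begin{equation}\label{eqnupm}
\nu^+ = \alpha*\nu_1 \qquad \textrm{and} \qquad \nu^- = \beta*\nu_1 .
\end{equation}
If $E \subset B_A^k$ is $A$-invariant, then $(u_1\nu_1 \otimes \cdots \otimes u_k\nu_1)(E)$ does not change under a diagonal translation of $(u_1,\ldots,u_k)$.
By \eqref{eqnupm} and Lemma \ref{lemdeck}(a), $(\nu^+)^{\otimes k}(E) = (\nu^-)^{\otimes k}(E)$.
So $B^k$ is ergodic, by Proposition \ref{properg}.

\emph{The power $B^{k+1}$ is not ergodic if $N$ is large.}
The $\sigma$-random walk is finitely supported and its projection to $\zz^5$ is transient.
So its inner lamps stabilise, and their final configuration defines an $A$-equivariant map $\omega : B_A \to \ff_2^{\zz^5}$.
Let $(P_j)_{j \geq 0}$ be the random walk on $\zz^5$ started at $P_0 = 0$ whose step distribution $\rho_0$ is uniform on $I^5$.
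Since $\sigma^j = \alpha*(\rho*\gamma)^{2j-1}*\rho*\alpha$, the law of $\omega$ under $\nu^+$ is that of
\begin{equation}\label{eqconf}
u + \sum_{j \geq 1} f_j(\,\cdot - P_j),
\end{equation}
where $u$ has law $\alpha$, the $f_j$ have law $\gamma$, and all these variables are independent of each other and of $(P_j)$.
Under $\nu^- = \beta*\rho*\alpha*\nu^+$, the same holds with $u$ of law $\beta$.

Let $E$ be the set of $(\eta_0,\ldots,\eta_k) \in B_A^{k+1}$ for which there is a $p \in \zz^5$ such that
\[
\big(\omega(\eta_0)(p+\cdot)|_W, \ldots, \omega(\eta_k)(p+\cdot)|_W\big) \in \mathcal{O}.
\]
This set is $A$-invariant: the inner lamps add the same configuration to all the entries, $\zz^5$ translates $p$, and $K$ acts trivially on $\omega$.

Take $k+1$ independent copies of \eqref{eqconf}, with first terms $u_0, \ldots, u_k$ and walks $P^0, \ldots, P^k$.
The $i$-th configuration is supported in $\bigcup_{j \geq 0} (W + P^i_j)$.
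Let $\mathcal{G}$ be the event that
\[
P^i_j - P^{i'}_{j'} \notin W - W + W - W \qquad \textrm{for all } i \neq i',\ j \geq 1 \textrm{ and } j' \geq 0.
\]
On $\mathcal{G}$, consider a window $W+p$; there are three cases.
\begin{itemize}
\item[(i)] The window meets $W + P^i_j$ for some $i$ and some $j \geq 1$.
Then the $k$ other configurations vanish on it.
As $k \geq 2$, the tuple of restrictions is not in $\mathcal{O}$.
\item[(ii)] Case (i) does not hold and $p \neq 0$.
Then the restrictions are supported in $W \cap (W+p)$, so they take at most two values, and again the tuple is not in $\mathcal{O}$.
\item[(iii)] $p = 0$.
Then case (i) cannot hold (take $j'=0$ in the definition of $\mathcal{G}$), and the tuple of restrictions is $(u_0,\ldots,u_k)$.
\end{itemize}
So, on $\mathcal{G}$, the event $E$ occurs if and only if $(u_0,\ldots,u_k) \in \mathcal{O}$.

The coordinates of a variable of law $\rho_0^m$ are independent, and each is a sum of $m$ independent uniform elements of $I$.
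Such a sum takes any given value with probability at most $1/(2N)$.
By Erd\H{o}s' solution of the Littlewood--Offord problem \cite{Erd}, applied conditionally on the absolute values of the terms, this probability is also at most $2^{-m}\binom{m}{\lfloor m/2 \rfloor} \leq m^{-1/2}$.
As $P^i_j - P^{i'}_{j'}$ has law $\rho_0^{j+j'}$,
\[
1 - \pp(\mathcal{G}) \leq (k+1)^2\, |W|^4 \sum_{m \geq 1} m\, \min\Big(\frac{1}{2N}, \frac{1}{\sqrt m}\Big)^5 ,
\]
which tends to $0$ as $N \to \infty$, by dominated convergence.
Choose $N$ so that it is less than $\frac12 (k+1)^{-(k+1)}$.
Lemma \ref{lemdeck}(b) then gives
\[
(\nu^-)^{\otimes(k+1)}(E) < \tfrac12 (k+1)^{-(k+1)} < (\nu^+)^{\otimes(k+1)}(E).
\]
By Proposition \ref{properg}, $B^{k+1}$ is not ergodic.
Since $B^n$ is a factor of $B^{n+1}$, the ergodic index is exactly $k$.

For the infinite index, take the data corresponding to $k=2$ and replace $\beta$ by $\alpha$.
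The first two steps are unchanged, and \eqref{eqnupm} now gives $\nu^+ = \nu^-$.
So all the powers of $B$ are ergodic, by Proposition \ref{properg}.
In all cases $B$ is non-trivial: the law of $\omega$ is quasi-invariant under the inner lamps, so it is not a Dirac mass.
\end{proof}

\begin{rmk}
Theorem \ref{teoindex} concerns the Poisson boundary of a given walk, and not the best amenable action of the group, which is the object of \cite[Problem H]{Mon06}.
On the groups of that theorem, triple ergodicity holds for some generating sets and fails for others.
The failure comes from the two ends of $\zz$, which allow the lamps on the two sides of the origin to have different laws.
\end{rmk}

\begin{ques}
Is the Poisson boundary of the group $F_2 \wr_X H_3$ of Example \ref{exahough} triply ergodic for every non-degenerate symmetric finitely supported measure?
\end{ques}

\end{document}
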